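\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hp}{\widehat{\psi}}
\allowdisplaybreaks

\begin{document}

\title[Current concentration and reconnection in viscous MHD]{Magnetic Islands in Viscous MHD: Spontaneous Current Concentration and Reconnection Faster than Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stability theorems for viscous, non-resistive MHD on $\T^3$ near the field $\mathbf e_3$ impose a symmetry that removes the $x_3$-independent horizontal magnetic field. We prove that this component can concentrate electric current spontaneously and, for small resistivity $\eta$, reconnect faster than diffusion by a power of $\eta$. The data are smooth, arbitrarily small and independent of $\eta$, and there is no forcing. Starting at rest from an explicit trigonometric field, the incompressible system reconnects a flux of at least $(\eta t)^{4/5}$, up to a logarithm, for $\eta^{-3/4}\le t\ll\eta^{-1}$, whereas diffusion gives $\eta t$. For every two-island field in a disc, within a time $\eta^{-\theta}$ with $\theta<1$, either the islands merge almost completely or the critical points of the flux function bifurcate. Without resistivity, every such field loses smoothness in finite time or has algebraically growing current in $L^2$. The last statement also holds for the compressible system near $(1,\mathbf 0,\mathbf e_3)$. The proofs use a localized virial identity and a quantitative form of continuous Steiner symmetrization.
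\end{abstract}
\maketitle

\section{Introduction}

\subsection{The systems and the equilibrium}
In a plasma of resistivity $\eta$, diffusion needs a time of order $\eta^{-1}$ to change the topology of the magnetic field. Solar flares and tokamak sawteeth are far quicker. The classical explanation has two parts: the non-resistive dynamics drives the current into thin layers, and these layers then reconnect. We prove a version of both statements, for fields arbitrarily close to a uniform one.

The compressible viscous, non-resistive magnetohydrodynamic (MHD) system is
\begin{equation}\label{cmhd}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho\mathbf u)=0,\\
&\rho\partial_t\mathbf u+\rho\mathbf u\cdot\nabla\mathbf u+\nabla P(\rho)-\mu\Delta\mathbf u-(\lambda+\mu)\nabla\dv\mathbf u=(\nabla\times\mathbf b)\times\mathbf b,\\
&\partial_t\mathbf b=\nabla\times(\mathbf u\times\mathbf b),\qquad \dv\mathbf b=0.
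\end{aligned}\right.
\end{equation}
We take $\mu>0$ and $2\mu+3\lambda\ge0$. The pressure is smooth, $P'>0$, and $P(\rho)\ge c\rho^q$ for large $\rho$ and some $q>1$. The energy relative to the equilibrium $(1,\mathbf 0,\mathbf e_3)$ is
\[
E=\int\Big(\frac12\rho|\mathbf u|^2+H(\rho)+\frac12|\mathbf b-\mathbf e_3|^2\Big),\qquad H(\rho)=\rho\int_1^\rho\frac{P(r)-P(1)}{r^2}\,dr .
\]
Li, Li, Wu and Xu \cite{LLWX} proved that this equilibrium is stable on $\T^3$ under a parity condition in $x_3$, and recorded the case without parity as open. Their condition makes the $x_3$-average of $(b_1,b_2)$ vanish.

We study this excluded component. Our solutions depend only on $t$ and $z=(x,y)=(x_1,x_2)$, and we write
\[
u=(u_1,u_2),\qquad B=(b_1,b_2)=\nabla^\perp\psi=(-\psi_y,\psi_x),\qquad j=\Delta\psi .
\]
Here $\psi$ is the flux function and $j$ is the vertical current. Under \eqref{cmhd}, $\psi$ is transported by $u$. Resistivity will be included in the incompressible system
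\begin{equation}\label{mhd}
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u+\nabla p-\mu\Delta u=B\cdot\nabla B,\qquad \dv u=0,\\
&\partial_t\psi+u\cdot\nabla\psi=\eta\Delta\psi,
\end{aligned}\right.
\end{equation}
with $\mu>0$ fixed and $0\le\eta\le1$. Its solutions are also three-dimensional solutions, with $\mathbf u=(u,0)$ and $\mathbf b=(B,1)$.

We use two cross-sections. On the unit disc $D$ the wall is no-slip and perfectly conducting, so the velocity and $\psi$ vanish on $\partial D$. On $\T^2=\mathbb R^2/\mathbb Z^2$ we call a state \emph{symmetric} about a line if $\psi,\rho,b_3$ and the tangential part of $u$ are even under reflection in that line, while $u_3$ and the normal part of $u$ are odd. Both systems preserve symmetry about horizontal and vertical lines.

A function $\psi\in C(\overline D)$, nonnegative and zero on $\partial D$, is a \emph{multi-island function} if:
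\begin{itemize}
\item[(I1)] for every $c>0$, all components of $\{\psi>c\}$ are simply connected;
\item[(I2)] for some $c_*>0$, a component of $\{\psi\ge c_*\}$ is the union of a null set and two distinct components $L_1,L_2$ of $\{\psi>c_*\}$, called the \emph{lobes}.
\end{itemize}
The basic example is a \emph{figure-eight function}. This is a function $\psi\in C^2(\overline D)$, positive in $D$ and zero on $\partial D$, whose critical points in $\overline D$ are two maxima and one saddle, all interior and nondegenerate. It satisfies (I1) because a hole would contain a local minimum. The saddle must then join two topological discs, which gives (I2). Among functions vanishing on $\partial D$, figure-eight functions form a $C^2$-open set.

\subsection{Main results}
Let $\cR=(0,\frac14)\times(0,\frac12)$. The flux trapped in $\cR$, and the flux reconnected by time $t$, are
\[
\mathcal M(t)=\max_{\overline\cR}\psi(t)-\max_{\partial\cR}\psi(t),\qquad
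\Phi(t)=\sup_{0\le\tau\le t}\big(\mathcal M(0)-\mathcal M(\tau)\big).
\]

\begin{thm}\label{thm1}
Let $(u_0,\psi_0)$ be smooth on $\T^2$ and symmetric about the four sides of $\cR$, with $\dv u_0=0$. Suppose that $\psi_0=A\sin^2(4\pi x)\sin^2(2\pi y)$ for a smooth function $A>0$, and that
\begin{equation}\label{rayleigh}
\int_{\T^2}\big(|u_0|^2+|\nabla\psi_0|^2\big)<32\pi^2\int_{\T^2}\psi_0^2 .
\end{equation}
There is $c>0$, independent of $\eta$, such that for $\eta>0$ the solution of \eqref{mhd} satisfies
\[
\Phi(t)\ge c\,\frac{(\eta t)^{4/5}}{|\log(\eta t)|^{2/5}}\qquad\text{whenever }\ \eta^{-3/4}\le t\le c\,\eta^{-1}.
\]
\end{thm}

Condition \eqref{rayleigh} holds for $u_0=0$ and every constant $A>0$, since then $\int|\nabla\psi_0|^2=\frac{80}{3}\pi^2\int\psi_0^2$. In the next two theorems, $\gamma>0$ is an absolute constant.

\begin{thm}\label{thm2}
Let $\psi_0\in C^\infty(\overline D)$ be any figure-eight function, and let $u_0\in C^\infty(\overline D)$ be divergence free and zero on $\partial D$. For every $\varepsilon>0$ there are $C,c,\eta_0>0$ such that, for $0<\eta<\eta_0$, the solution of \eqref{mhd} has the following property. At some time
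\[
t\le C\eta^{-1/(1+\gamma)},
\]
either $\psi(t)$ is no longer a figure-eight function, or one of its lobes has area at most $\varepsilon$. Moreover,
\begin{equation}\label{peak}
\sup_{0<t\le\eta^{-1/2}}\|j(t)\|_{L^\infty}\ge c\,\eta^{-\gamma/4}.
\end{equation}
\end{thm}

\begin{thm}\label{thm3}
Let $\psi_*$ be a smooth multi-island function. Work either on $D$, or on $\T^2$ with symmetry about both axes. In the second case, assume that $\psi_*$ has compact support in $Q=(0,\frac12)^2\subset D$, and extend it from $Q$ by reflection. There is $E_*>0$ such that every global smooth $x_3$-independent solution of \eqref{cmhd}, with $E(0)\le E_*$ and with $\psi(0)$ a positive multiple of $\psi_*$, satisfies
\begin{equation}\label{growth}
\lim_{n\to\infty}\int_n^{n+1}\|j\|_{L^2}^2\,dt=\infty,\qquad
\liminf_{T\to\infty}\frac1{T^{1+\gamma}}\int_0^T\|j\|_{L^2}^2\,dt>0 .
\end{equation}
The same holds for \eqref{mhd} with $\eta=0$, with no restriction on the energy. For a global smooth solution of \eqref{mhd} with $\eta=0$ and the data of Theorem \ref{thm1}, the second part of \eqref{growth} holds with $\frac14$ in place of $\gamma$.
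\end{thm}

Three comments explain the content of these results.

First, the reconnection is faster than diffusive and is generated by the field itself. If $\psi$ solved the heat equation, we would have $\Phi(t)\le2\eta t\|\Delta\psi_0\|_{L^\infty}$. At $t=\eta^{-3/4}$, Theorem \ref{thm1} exceeds this bound by the factor $\eta^{-1/20}$, up to a logarithm. Under the heat equation a figure-eight function also keeps its type, and almost keeps the areas of its lobes, for a time $c\eta^{-1}$. In both theorems the fluid may start at rest, so that all motion is caused by the Lorentz force.

Second, the hypothesis of Theorem \ref{thm2} is purely topological. It requires no symmetry, smallness, genericity or closeness to a special solution. The same is true of Theorem \ref{thm3} for \eqref{mhd} on $D$. By the maximum principle and Hopf's lemma, the first alternative in Theorem \ref{thm2} can occur only through a change in the number of interior critical points or their degeneration.

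Third, the parity condition in \cite{LLWX} cannot be dropped, and without it boundedness fails already in $H^1$. Take a figure-eight function on a small disc in $Q$, compose it with $r\mapsto e^{-1/r}$, and extend by zero to obtain $\psi_*$. The data $(1,\mathbf0,\mathbf e_3+\varepsilon(\nabla^\perp\psi_*,0))$ on $\T^3$ are arbitrarily small perturbations in every $H^s$, and they satisfy the zero-mean conditions of \cite{LLWX}. Their solutions either lose smoothness in finite time or obey \eqref{growth}.

\subsection{Background}
Stability on $\T^3$ under the parity condition goes back to Pan, Zhou and Zhu \cite{PZZ} in the incompressible case. For Diophantine background fields, see Chen, Zhang and Zhou \cite{CZZ} and Wu and Zhai \cite{WZ}.

Syrovatskii \cite{Sy}, Parker \cite{Pa72} and Moffatt \cite{Mo} argued that a field of nontrivial topology generally cannot relax to a smooth equilibrium, and forms current sheets instead. Coalescing islands are a standard example \cite{LS}. Enciso and Peralta-Salas \cite{EP} proved that locally generic fields in axisymmetric toroidal domains are not topologically equivalent to any smooth equilibrium. That result is static and gives no rate. Beekie, Friedlander and Vicol \cite{BFV} constructed special solutions of Moffatt's relaxation equations with growing current. Theorem \ref{thm3} gives a rate, for the MHD equations themselves and for a whole topological class.

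The Sweet--Parker model \cite{Sw,Pa57}, in the viscous form of Park, Monticello and White \cite{PMW}, predicts the reconnection time $\eta^{-3/4}$. Thin sheets may also produce secondary islands \cite{LSC}. Rigorous examples of reconnection were given by Caro, Ciampa and Luc\`a \cite{CCL}, by perturbing decaying eigenfields. The closest earlier result is that of Ciampa and Luc\`a \cite{CL}. They constructed three-dimensional examples that reconnect before the resistive time, through enhanced dissipation caused by advection. Constantin and Hu \cite{CH} proved reconnection without resistivity in a model with electron inertia. As far as we know, there is no earlier superdiffusive lower bound on the reconnected flux for fixed smooth data without forcing. Nor do we know an earlier bound below the resistive time that covers every field of a given topology.

\subsection{The residual Lorentz force}
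The main step toward Theorems \ref{thm2} and \ref{thm3} is a static inequality. If $\psi$ has two quantitatively separated lobes and $\|\psi\|_{H^2}\le\Lambda$, then
\begin{equation}\label{key}
\sup\Big\{\int B\otimes B:\nabla v\ :\ v\in C_c^\infty,\ \dv v=0,\ \|\nabla v\|_{L^\infty}\le1\Big\}\ge\Lambda^{-N}
\end{equation}
for an absolute constant $N$. No pressure can therefore balance the Lorentz force, and the remainder must be carried by the velocity. Since the total viscous dissipation is finite, $\Lambda$ has to grow. If $\eta>0$, this growth is limited in turn by the total Ohmic dissipation, so the lobes cannot persist. The idea of deriving growth from a finite dissipation and a geometric lower bound comes from the work of Kiselev and Yao \cite{KY} on porous media.

To prove \eqref{key}, we slide each chord of each superlevel set toward the center of the disc. This is the generator of Brock's continuous Steiner symmetrization \cite{Br}. That symmetrization has been used to prove radial symmetry of steady Euler flows, under a sign condition on the vorticity \cite{GPSY} or with one stagnation point \cite{WaZh}; see also \cite{FWZ}. We show that the sliding releases magnetic energy at a rate controlling a \emph{reflection defect}. If the defect is very small, then $\psi$ is almost constant on many round circles. This is impossible near a saddle, because two disjoint discs cannot nearly fill a third. Finally, (I1) allows us to approximate the sliding by a smooth incompressible motion.

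\subsection{The neutral layer}
Theorem \ref{thm1} uses a simpler variation and gives better exponents. Condition \eqref{rayleigh} keeps $\int(\psi_x^2-\psi_y^2)$ positive, whereas this integral vanishes for an isolated equilibrium, by the classical virial identity (see \cite{CC}). As long as little flux has reconnected, the excess stress must pass through the layer $\{\psi<2\delta\}$ that separates neighboring islands. Resistivity, however, flattens $\psi$ in this layer. These two facts are incompatible when $\delta\ll(\eta t)^{4/5}$, up to a logarithm.

\begin{rem}
The exponents are not expected to be sharp, and the proof gives only $\gamma=1/52002$. We do not obtain the Sweet--Parker rate. We also do not exclude that secondary islands appear in Theorem \ref{thm2} before the lobes merge.
\end{rem}

\begin{rem}
For $\eta>0$ the solutions are global, so Theorems \ref{thm1} and \ref{thm2} are unconditional. For $\eta=0$ we do not decide between a finite-time singularity and \eqref{growth}.
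\end{rem}

\subsection{Organization}
Section \ref{pre} contains the energy bounds, two Sobolev inequalities and the geometric notation. In Section \ref{apr} we estimate the reflection defect, the Lorentz force, the viscous dissipation and the stress in the neutral layer. Section \ref{clo} combines these estimates with the energy bounds and proves the theorems.

The notation $f\lesssim g$ stands for $f\le Cg$. Constants may depend on $\mu$, $P$, the data and the parameter $\sigma$ introduced below, but never on $t$, $\eta$, $\delta$ or $\Lambda$. The area of a set $U$ is $|U|$.

\section{Preliminaries}\label{pre}

For $\eta>0$ and the data above, \eqref{mhd} has a unique global solution with $(u,B)\in C([0,\infty);H^1)\cap L^2_{\rm loc}([0,\infty);H^2)$, and this solution is smooth for $t>0$ \cite{DL,ST}. For these solutions, and for smooth non-resistive solutions of either system, the energy identity gives
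\begin{equation}\label{energy}
\sup_{t}\|(\sqrt\rho\,u,B)\|_{L^2}^2+\int_0^\infty\big(\|\nabla u\|_{L^2}^2+\eta\|j\|_{L^2}^2\big)dt\lesssim1,
\end{equation}
where $\rho=1$ for \eqref{mhd}. The maximum principle gives $0\le\psi\le\max\psi_0$. For \eqref{mhd}, the flow $X_t$ of $u$ consists of area-preserving homeomorphisms. Integrating along trajectories, we get
\begin{equation}\label{slip}
\|\psi(t)-\psi_0\circ X_t^{-1}\|_{L^r}\le\eta\int_0^t\|j\|_{L^r}\,d\tau,\qquad r=2,\infty.
\end{equation}
For \eqref{cmhd}, we have $H(\rho)\gtrsim\min\{|\rho-1|,|\rho-1|^2\}$, and $H(\rho)\gtrsim\rho^q$ for large $\rho$. Hence
\begin{equation}\label{density}
\|\rho\|_{L^q}\lesssim1,\qquad \|\rho-1\|_{L^1}\le C_P\big(E(0)^{1/2}+E(0)\big).
\end{equation}

Let $\mathcal X$ be the set of nonnegative $\psi\in C^2(\overline D)$ that vanish on $\partial D$. We extend such functions by zero. Their derivatives and norms are always taken in $D$.

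\begin{lem}\label{lem taylor}
Let $\psi\in\mathcal X$ and $\|\psi\|_{H^2}\le\Lambda$. Then
\begin{equation}\label{sob}
\|\nabla\psi\|_{L^4}\lesssim\Lambda,\qquad |\psi(z)-\psi(z')|\lesssim\Lambda|z-z'|^{1/2}\quad(z,z'\in\mathbb R^2).
\end{equation}
For each $K>0$ there is a set $Y_K$ with $|Y_K|\lesssim\Lambda^2K^{-2}$ such that
\begin{equation}\label{taylor}
|\psi(z')-\psi(z)-\nabla\psi(z)\cdot(z'-z)|\le K|z'-z|^2\qquad(z\in D\setminus Y_K,\ z'\in\overline D).
\end{equation}
\end{lem}

\begin{proof}
The bounds \eqref{sob} are Sobolev embeddings. Let $f$ be an $H^2(\mathbb R^2)$ extension of $\psi|_D$ with norm $\lesssim\Lambda$, and let $M$ be the maximal function of $|\nabla^2f|^2$. Let $p_r$ be the mean of $\nabla f$ over the disc with center $z$ and radius $r=|z'-z|$. The scaled embedding $H^2\subset C^0$ and Poincar\'e's inequality give
\[
|f(z')-f(z)-p_r\cdot(z'-z)|\lesssim r^2M(z)^{1/2},\qquad |p_r-p_{r/2}|\lesssim rM(z)^{1/2}.
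\]
Summing the second bound over dyadic radii gives $|p_r-\nabla\psi(z)|\lesssim rM(z)^{1/2}$. Now take $Y_K=\{M>cK^2\}$ and use the weak $(1,1)$ inequality.
\end{proof}

The next estimate is a local form of the inequality of Lions and Villani \cite{LV}.

\begin{lem}\label{lem LV}
If $\psi\ge0$ is smooth on $\T^2$ and $\delta>0$, then $\int_{\{\psi<2\delta\}}|\nabla\psi|^4\lesssim\delta^2\|\Delta\psi\|_{L^2}^2$.
\end{lem}

\begin{proof}
Integration by parts gives
\[
\int_{\{\psi<2\delta\}}|\nabla\psi|^4=\int(2\delta-\psi)_+\dv(|\nabla\psi|^2\nabla\psi)\lesssim\delta\int_{\{\psi<2\delta\}}|\nabla\psi|^2|\nabla^2\psi| .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

We next define chords. Let $\psi\in\mathcal X$, fix $y$, and put $f=\psi(\cdot,y)$. A \emph{chord of level} $c>0$ is a component $I=(a_I,b_I)$ of $\{f>c\}$, and $m_I=(a_I+b_I)/2$ is its midpoint. For almost every $c$ there are finitely many chords, and $f'(a_I)>0>f'(b_I)$. For bounded Borel $G$, the area formula reads
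\begin{equation}\label{area}
\int G\,(f')_+\,dx=\int_0^\infty\sum_IG(a_I)\,dc,\qquad \int G\,(f')_-\,dx=\int_0^\infty\sum_IG(b_I)\,dc .
\end{equation}
A point $z\in D$ with $\psi_x(z)\ne0$ is an endpoint of exactly one chord $I$ of level $\psi(z)$. We denote the other endpoint by $z^*$ and put $\zeta(z)=m_I\psi_x(z)$. At all other points we put $\zeta=0$. Thus $|\zeta|\le|\psi_x|$.

By rotation, we obtain $z^*$ and $\zeta_e$ for chords in any direction $e\in\mathbb S^1$. With $R_e\xi=\xi-2(\xi\cdot e)e$, the \emph{reflection defect} is
\[
S_e=\int_{\{\partial_e\psi>0\}}|\nabla\psi(z^*)-R_e\nabla\psi(z)|^2\,dz .
\]

Finally, we quantify (I2). Let $\sigma>0$. A nonnegative $\hp\in C(\overline D)$, zero on $\partial D$, is \emph{$\sigma$-admissible} if it satisfies (I1) and the following condition. For some $c_*>0$, two distinct components $L_1,L_2$ of $\{\hp>c_*\}$ lie in one component of $\{\hp\ge c_*\}$, and there are components $U_i\subset L_i$ of $\{\hp>c_*+3\sigma\}$ with
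\begin{equation}\label{adm}
|U|^{1/2}<|U_1|^{1/2}+|U_2|^{1/2}.
\end{equation}
Here $U$ is the component of $\{z\in D:\hp(z)>c_*-3\sigma\}$ containing $L_1\cup L_2$.

\begin{lem}\label{lem adm}
\textup{(i)} A multi-island function is $\sigma$-admissible for all small $\sigma$.

\textup{(ii)} A figure-eight function $\psi$ with saddle value $c_*$ is $\sigma$-admissible if both lobes have area greater than $\varepsilon$ and $|\{z\in D:|\psi-c_*|\le3\sigma\}|\le\varepsilon/2$.
\end{lem}

\begin{proof}
(i) Fix $z_i\in L_i$, and let $U_i$ be the component containing $z_i$. As $\sigma\downarrow0$, the set $U_i$ increases to $L_i$. The compact connected sets $\overline U$ decrease to the component in (I2). Hence $|U|\to|L_1|+|L_2|$, and \eqref{adm} follows.

(ii) Each lobe meets $\{\psi>c_*+3\sigma\}$, and each component of this set contains a maximum. So it has exactly two components $U_i\subset L_i$, and $|U_i|>\varepsilon/2$. Since $|U|\le|U_1|+|U_2|+\varepsilon/2$, we obtain \eqref{adm}.
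\end{proof}

\section{A priori estimates}\label{apr}

The first three subsections concern a single function and do not use the equations. In Lemmas \ref{lem lower} and \ref{lem force} we assume that
\begin{equation}\label{ass}
\psi\in\mathcal X,\qquad\|\psi\|_{H^2}\le\Lambda,\qquad\|\psi-\hp\|_{L^\infty}\le\delta:=\Lambda^{-2000},
\end{equation}
where $\hp$ is $\sigma$-admissible and $\Lambda\ge\Lambda_0(\sigma)$ is large. We set $N=26000$ and $\gamma=1/(2N+2)$.

\subsection{Upper estimate of $S_e$}
The variation $\zeta_e$ lowers the magnetic energy at the rate $\int\zeta_e\Delta\psi$. We show that this rate controls $S_e$. Since $\zeta_e$ may be discontinuous, we use second differences.

\begin{lem}\label{lem upper}
For $\psi\in\mathcal X$ and $e\in\mathbb S^1$, we have $S_e\le4\int_D\zeta_e\Delta\psi$.
\end{lem}

\begin{proof}
Take $e=e_1$. For $h\in\mathbb R^2$ write $\psi_h=\psi(\cdot+h)$ and $\zeta_h=\zeta(\cdot+h)$. By \eqref{area}, $\int\psi\zeta=0$. Therefore
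\[
Z(h):=\int_{\mathbb R^2}(\psi_h+\psi_{-h}-2\psi)\zeta=\int_{\mathbb R^2}(\psi_h\zeta+\psi\zeta_h).
\]
On each horizontal line, let $I$ run over the chords of $\psi$ of level $c$, and $J$ over those of $\psi_h$ of level $c'$. At the endpoints of $J$ we have $\zeta_h=(m_J+h_1)\partial_x\psi_h$. The layer-cake formula and \eqref{area} give
\begin{equation}\label{Zh}
Z(h)=h_1\int\psi\,\partial_x\psi_h+\iiint\sum_{I,J}\Gamma(I,J)\,dc'\,dc\,dy,
\end{equation}
where
\[
\Gamma(I,J)=m_I\big(\mathbf 1_J(a_I)-\mathbf 1_J(b_I)\big)+m_J\big(\mathbf 1_I(a_J)-\mathbf 1_I(b_J)\big).
\]
For almost every $(y,c,c')$ the intervals have no common endpoint. If they are nested or disjoint, then $\Gamma=0$. If they partially overlap, then $\Gamma=|m_I-m_J|$. In particular $\Gamma\ge0$.

Now let $h=\varepsilon e_k$, $k=1,2$, and $c'=c+\varepsilon s$. Fix a chord $I$ of a regular level. Let $\xi,\xi^*$ be the gradients of $\psi$ at its left and right endpoints, and put $\alpha=\xi_1>0$ and $\beta=-\xi_1^*>0$. By the implicit function theorem, there is a chord $J$ with
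\[
a_J-a_I=\varepsilon\frac{s-\xi_k}{\alpha}+o(\varepsilon),\qquad b_J-b_I=\varepsilon\frac{\xi_k^*-s}{\beta}+o(\varepsilon).
\]
If $s$ lies strictly between $\xi_k$ and $\xi^*_k$, the two shifts have the same sign. Then $I$ and $J$ partially overlap for small $\varepsilon$, and
\[
\varepsilon^{-1}\Gamma(I,J)\to\frac{|s-\xi_k|}{2\alpha}+\frac{|\xi_k^*-s|}{2\beta}.
\]
The integral of this limit over such $s$ is $\frac14(\frac1\alpha+\frac1\beta)(\xi_k^*-\xi_k)^2$.

The first term of \eqref{Zh} vanishes for $k=2$, and equals $-\varepsilon^2\int\psi_x^2+o(\varepsilon^2)$ for $k=1$. Moreover, $\int\psi_x^2=\iint\sum_I(\alpha+\beta)\,dc\,dy$, and
\[
\frac14\Big(\frac1\alpha+\frac1\beta\Big)(\alpha+\beta)^2-(\alpha+\beta)=\frac14\Big(\frac1\alpha+\frac1\beta\Big)(\alpha-\beta)^2 .
\]
Fatou's lemma and \eqref{area} now yield
\begin{equation}\label{fatou}
\liminf_{\varepsilon\downarrow0}\frac{Z(\varepsilon e_1)+Z(\varepsilon e_2)}{\varepsilon^2}\ge\frac14\iint\sum_I\Big(\frac1\alpha+\frac1\beta\Big)|\xi^*-R_e\xi|^2\,dc\,dy\ge\frac14S_e .
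\end{equation}

It remains to bound the left side by $\int_D\zeta\Delta\psi$. The points at distance more than $\varepsilon$ from $\partial D$ contribute $\int_D\zeta\Delta\psi+o(1)$. The remaining strip has area $O(\varepsilon)$. On it, the second difference quotients of the zero extension lie between $-C(\psi)$ and $C(\psi)/\varepsilon$, because the outer normal derivative of $\psi$ is nonpositive. So it suffices to show that $\limsup\zeta(z)\le0$ as $z$ tends to any point $(x_0,y_0)\in\partial D$.

At that point $\psi_x=-|\nabla\psi|x_0$. If this number is zero, then $\zeta\to0$. If it is positive, then $x_0<0$ and nearby points $z$ are left endpoints. Thus $2m_I\le x+\sqrt{1-y^2}$, which tends to zero. The negative case is symmetric.
\end{proof}

\subsection{Lower estimate of $S_e$}
A small defect produces round level curves, and these are incompatible with \eqref{adm}.

\begin{lem}\label{lem lower}
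Under \eqref{ass}, we have $\int_{\mathbb S^1}S_e\,de>\Lambda^{-216}$.
\end{lem}

\begin{proof}
Suppose not. We claim that if $c\ge\sigma$ and $\psi(z_0)\ge c+\frac32\sigma$, then there is a closed round disc $\mathbb D\ni z_0$ such that
\begin{equation}\label{disc}
\psi>c-\tfrac14\sigma\ \text{ on }\mathbb D,\qquad\psi<c+\tfrac54\sigma\ \text{ on }\partial\mathbb D .
\end{equation}
Set
\[
s=\Lambda^{-4},\qquad K=\Lambda^{62},\qquad h=\Lambda^{-82}.
\]
By \eqref{sob}, $\psi$ varies by less than $\sigma/4$ over distances $O(\Lambda^{-3})$.

\smallskip
\noindent\emph{Step 1: choice of a base point.} On $D\times\mathbb S^1$ consider the measure $d\mathfrak m=(\partial_e\psi(a))_+\,da\,de$. Call a pair $(a,e)$ with $\partial_e\psi(a)>0$ \emph{bad} if
\[
|\nabla\psi(a^*)-R_e\nabla\psi(a)|>\Lambda^{-16}\qquad\text{or}\qquad a^*\in Y_K.
\]
By Cauchy--Schwarz, pairs of the first kind have mass $\lesssim\Lambda^{16}\Lambda^{-108}\Lambda$. By \eqref{area}, pairs of the second kind have mass
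\[
\lesssim\int_{Y_K}|\nabla\psi|\lesssim\Lambda|Y_K|^{3/4}\lesssim\Lambda^{5/2}K^{-3/2}.
\]
So the bad pairs have mass at most $\Lambda^{-90}$.

Write $g=|\nabla\psi(a)|$, and let $\theta$ be the signed angle from $\nabla\psi(a)$ to $e$. Call the point $a$ \emph{bad} if the set of angles with $\cos\theta\ge s$ and $(a,e)$ bad has measure at least $h$. The fiber over a bad point has mass $2g$, and its bad pairs have mass at least $gsh$. Hence the pairs over bad points have total mass at most $2\Lambda^{-90}/(sh)=2\Lambda^{-4}$. The pairs with $g<s$ have mass $\lesssim s$. Those with $\cos\theta<s$ have mass $\lesssim s^2\Lambda$.

Let $O$ be the open disc with center $z_0$ and radius $\Lambda^{-3}$. Then $\psi>c+\frac54\sigma$ on $O$. On each oriented line through $O$, and for each level in $(c,c+\sigma)$, exactly one chord meets $O$. By \eqref{area}, the pairs for which $\psi(a)\in(c,c+\sigma)$ and the segment $[a,a^*]$ meets $O$ have mass $4\pi\sigma\Lambda^{-3}$. This exceeds the sum of all the masses above. We may therefore fix one such pair $(a,e_0)$ with $g\ge s$ and $\cos\theta_0\ge s$, for which neither the pair nor the point $a$ is bad.

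\smallskip
\noindent\emph{Step 2: the circle.} Choose coordinates in which $a=0$ and $\nabla\psi(a)=ge_1$. Put $c'=\psi(a)$ and $e_\theta=(\cos\theta,\sin\theta)$. Call $\theta\in(-\frac\pi2,\frac\pi2)$ \emph{good} if $\cos\theta\ge s$ and $(a,e_\theta)$ is not bad. Every interval of length $h$ in $\{\cos\theta\ge s\}$ contains a good angle. Write the other endpoint of the chord in direction $e_\theta$ as
\[
a^*(\theta)=d(\theta)\cos\theta\,e_\theta .
\]
For good $\theta$ we have $0<d(\theta)\le2/s$. We show that, for good $\theta,\theta'$ with $0<\tau:=|\theta'-\theta|\le2h$,
\begin{equation}\label{step}
d(\theta')\le(1+\Lambda^{-3}\tau)\,d(\theta).
\end{equation}

Put $d=d(\theta)$, $a^*=a^*(\theta)$ and $z'=(1+\Lambda^{-3}\tau)d\cos\theta'e_{\theta'}$. Then $|z'-a^*|\le2d\tau$. The polynomial $G(z)=g(z\cdot e_1-|z|^2/d)$ satisfies
\[
G(a^*)=0,\qquad\nabla G(a^*)=R_{e_\theta}\nabla\psi(a),\qquad G(z')\le-gd\Lambda^{-3}\tau s^2 .
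\]
Also $\nabla G(a^*)\cdot(z'-a^*)=G(z')+\frac gd|z'-a^*|^2$. If $z'\in\overline D$, then \eqref{taylor} at $a^*$ gives
\begin{align*}
\psi(z')-c'&\le-gd\Lambda^{-3}\tau s^2+4gd\tau^2+2\Lambda^{-16}d\tau+4Kd^2\tau^2\\
&\le gd\tau\big(-\Lambda^{-11}+8h+2\Lambda^{-16}s^{-1}+16Khs^{-2}\big)<0,
\end{align*}
since the last three terms are $O(\Lambda^{-12})$. If $z'\notin\overline D$, then $\psi(z')=0<c'$. In both cases the chord in direction $e_{\theta'}$ ends before $z'$. This proves \eqref{step}.

Any two good angles are joined by a monotone chain of good angles with steps at most $2h$. Applying \eqref{step} in both directions, we get $|\log(d(\theta)/d(\theta_0))|\le\pi\Lambda^{-3}$ for all good $\theta$. There is a good angle in $[0,h]$, so $d_0:=d(\theta_0)\le4$.

Let
\[
\mathbb D=\{r\,d_0\cos\theta\,e_\theta:\ 0\le r\le1,\ |\theta|\le\tfrac\pi2\},
\]
a closed disc of diameter $d_0$. Every angle in $[-\frac\pi2,\frac\pi2]$ is within $O(s)$ of a good angle. So each point of $\partial\mathbb D$ is within $O(\Lambda^{-3})$ of some $a^*(\theta)$, where $\psi=c'$. Each point of $\mathbb D$ is within $O(\Lambda^{-3})$ of some segment $[a,a^*(\theta)]$, on which $\psi\ge c'$. This proves \eqref{disc}. The set $O$ meets $[a,a^*(\theta_0)]\subset\mathbb D$ and misses $\partial\mathbb D$. Thus $z_0\in\mathbb D$, and the claim follows.

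\smallskip
\noindent\emph{Step 3: three discs.} We may assume $\delta\le\sigma/4$. Pick $z_i\in U_i$, and apply the claim with $c=c_*+\sigma$. We obtain discs $\mathbb D_i\ni z_i$ with $\hp>c_*$ on $\mathbb D_i$ and $\hp<c_*+3\sigma$ on $\partial\mathbb D_i$. By connectedness,
\[
U_i\subset\mathbb D_i\subset L_i,\qquad i=1,2.
\]
In particular $\mathbb D_1$ and $\mathbb D_2$ are disjoint.

If $c_*\ge3\sigma$, apply the claim at $z_1$ with $c=c_*-2\sigma$. We obtain a disc $\mathbb D_0\ni z_1$ with $\hp>c_*-3\sigma$ on $\mathbb D_0$ and $\hp<c_*$ on $\partial\mathbb D_0$. The lobes lie in one component of $\{\hp\ge c_*\}$, so $L_1\cup L_2\subset\mathbb D_0\subset U$. If $c_*<3\sigma$, then $U=D$, and these inclusions hold with $\mathbb D_0=D$. In either case the radius of $\mathbb D_0$ is at least the sum of the radii of $\mathbb D_1$ and $\mathbb D_2$. Hence $|U|^{1/2}\ge|U_1|^{1/2}+|U_2|^{1/2}$, contrary to \eqref{adm}.
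\end{proof}

\subsection{Estimate of the Lorentz force}
We now approximate $\zeta_e$ by a function of the form $B\cdot\nabla\Theta$, that is, by an incompressible variation of $\psi$. This is where (I1) is used.

\begin{lem}\label{lem force}
Under \eqref{ass}, there is a divergence-free $v\in C_c^\infty(\{\psi>0\})$ such that
\[
\|\nabla v\|_{L^\infty}\le1,\qquad\int B\otimes B:\nabla v\ge\Lambda^{-N}.
\]
\end{lem}

\begin{proof}
By Lemmas \ref{lem upper} and \ref{lem lower}, we may rotate the coordinates so that
\begin{equation}\label{gain}
\int\zeta\Delta\psi\ge\frac{\Lambda^{-216}}{8\pi},\qquad\zeta=\zeta_{e_1}.
\end{equation}
By \eqref{sob}, we can choose $\ell=c(\delta/\Lambda)^2$ so that $\psi$ varies by at most $\delta$ over distances at most $4\ell$.

\smallskip
\noindent\emph{Step 1: the stream function.} For integers $k\ge7$, let
\[
K_k=\{\psi\ge(k-1)\delta\},\qquad O_k=\{\hp>(k-4)\delta\}.
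\]
The $4\ell$-neighborhood of $K_k$ lies in $O_k$, and $\psi>(k-5)\delta$ on $O_k$. For $z\in O_k$, let $m_k(z)$ be the abscissa of the midpoint of the maximal horizontal segment of $O_k$ through $z$. Then $|m_k|\le1$, and $\partial_xm_k=0$ in $O_k$ in the sense of distributions. By (I1), there is a locally Lipschitz $\varphi_k$ on $O_k$ with $\nabla\varphi_k=(0,m_k)$.

Let $\widetilde\varphi_k$ and $\widetilde m_k$ be the mollifications at scale $\ell$, with a nonnegative kernel. They are defined on the $3\ell$-neighborhood of $K_k$. Each component of the $2\ell$-neighborhood is covered by a connected union of $O(\ell^{-2})$ grid squares of side $\ell/2$, all lying in the $3\ell$-neighborhood. After subtracting a constant on each component, we therefore have
\[
|\widetilde\varphi_k|+|\nabla\widetilde\varphi_k|+|\nabla^2\widetilde\varphi_k|\lesssim\ell^{-1}\quad\text{on the $2\ell$-neighborhood of }K_k.
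\]
Fix $0\le\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi(\cdot-k)=1$, and set
\[
\Theta=\sum_{k\ge7}\chi(\psi/\delta-k)\,\widetilde\varphi_k .
\]
This is a $C^2$ function supported in $\{\psi\ge6\delta\}$. Using $B\cdot\nabla\psi=0$ and \eqref{sob}, we get
\begin{equation}\label{Theta}
B\cdot\nabla\Theta=\psi_x\sum_{k\ge7}\chi(\psi/\delta-k)\,\widetilde m_k,\qquad\|\Theta\|_{H^2}\lesssim\ell^{-1}\delta^{-2}\Lambda^2\lesssim\Lambda^{8004}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the error.} Put $F=B\cdot\nabla\Theta-\zeta$, so that $|F|\le2|\psi_x|$. Suppose that $z=(x,y)$ satisfies $\psi_x(z)\ne0$ and $c=\psi(z)>7\delta$. Let $I$ be the chord with endpoint $z$, and let $I^-$ be the chord of level $c-7\delta$ containing $I$. We claim that
\begin{equation}\label{Fpt}
|F(z)|\le|\psi_x(z)|\,\big(|I^-|-|I|\big).
\end{equation}
Indeed, the weights in \eqref{Theta} sum to one at $z$, and only indices with $|c-k\delta|<\delta$ occur. Fix such a $k$ and a point $z'$ with $|z'-z|<\ell$. Let $J$ be the range of abscissas of the maximal horizontal segment of $O_k$ through $z'$. Since $\overline I\times\{y\}\subset K_k$, we have $I\subset J$. On $J\times\{y\}$ we have $\psi>(k-6)\delta>c-7\delta$, so $J\subset I^-$. Thus $|m_k(z')-m_I|\le|I^-|-|I|$, and \eqref{Fpt} follows.

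Fix $y$, put $f=\psi(\cdot,y)$, and let $\varsigma=C\delta^{1/3}\|f''\|_{L^2}^{2/3}$. Suppose that, moving downhill from $x$, one reaches a critical point of $f$ after a drop of at most $7\delta$. Integrating over this monotone stretch gives
\[
\tfrac23|f'(x)|^{3/2}\le\int|f'|^{1/2}|f''|\le(7\delta)^{1/2}\|f''\|_{L^2},
\]
and so $|f'(x)|\le\varsigma$. This applies to all points with $f\le7\delta$, except those on the two monotone stretches that end on $\partial D$. Hence $\int_{\{f\le7\delta\}}|F|\,dx\lesssim\delta+\varsigma$.

For $c>7\delta$, we divide the chords $I$ of level $c$ into two classes. If $I$ is the only such chord in $I^-$, then $I^-\setminus I\subset\{c-7\delta<f\le c\}$, and these sets are disjoint for different $I$. Otherwise, one endpoint of $I$ faces another chord inside $I^-$. A critical point lies between the two chords, so $|f'|\le\varsigma$ at that endpoint. By \eqref{Fpt} and \eqref{area},
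\[
\int_{\{f>7\delta\}}|F|\,dx\lesssim\int_{7\delta}^\infty|\{c-7\delta<f\le c\}|\,dc+\int_{\{|f'|\le\varsigma\}}|f'|\,dx\lesssim\delta+\varsigma .
\]
Integration in $y$ gives $\|F\|_{L^1}\lesssim\delta^{1/3}\Lambda$. Since $\|F\|_{L^4}\lesssim\Lambda$, interpolation gives $\|F\|_{L^2}\lesssim\delta^{1/9}\Lambda$.

\smallskip
\noindent\emph{Step 3: the test field.} Let $w=\nabla^\perp\Theta$. Since $B\cdot\nabla B=\frac12\nabla|B|^2-\Delta\psi\nabla\psi$, we obtain from \eqref{gain} that
\[
\int(B\cdot\nabla B)\cdot w=\int\Delta\psi\,B\cdot\nabla\Theta\ge\frac{\Lambda^{-216}}{8\pi}-C\delta^{1/9}\Lambda^2\ge2\Lambda^{-217}.
\]
Let $\widetilde w$ be the mollification of $w$ at the scale $r=\Lambda^{-17000}<\ell$. It is divergence free and compactly supported in $\{\psi>0\}$. By \eqref{Theta}, we have $\|\nabla\widetilde w\|_{L^\infty}\lesssim\Lambda^{25004}$ and
\[
\Big|\int(B\cdot\nabla B)\cdot(w-\widetilde w)\Big|\lesssim\Lambda^2\|w-\widetilde w\|_{L^4}\lesssim\Lambda^2r^{1/2}\|\nabla w\|_{L^2}\lesssim\Lambda^{-494}.
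\]
After an integration by parts, $v=-\widetilde w/\|\nabla\widetilde w\|_{L^\infty}$ has the required properties.
\end{proof}

\begin{rem}
Lemmas \ref{lem adm} and \ref{lem force} show in particular that no multi-island function in $C^2(\overline D)$ is the stream function of a steady Euler flow or of a magnetostatic equilibrium.
\end{rem}

\subsection{Estimate of the viscous dissipation}
Consider a solution as in Theorem \ref{thm2} or Theorem \ref{thm3}. In the periodic case, the symmetry gives $u\cdot n=0$ on $\partial Q$. So $Q$ is invariant, and $\psi(t)|_Q$ has compact support in $Q$. We regard this restriction as an element of $\mathcal X$ and take all norms over $Q$. In all cases, $\|\psi\|_{H^2}\lesssim\|j\|_{L^2}$ and $\|u\|_{H^1}\lesssim\|\nabla u\|_{L^2}$. Define
\[
\mathcal J_n=\int_n^{n+1}\|j\|_{L^2}^2\,dt,\qquad\mathcal V_n=\int_n^{n+1}\|\nabla u\|_{L^2}^2\,dt .
\]

\begin{lem}\label{lem diss}
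There is $\Lambda_1=\Lambda_1(\sigma)\ge1$ with the following property. Let $\Lambda\ge\Lambda_1(1+\mathcal J_n)^{1/2}$. Suppose that, for each $t\in(n,n+1)$, the function $\psi(t)$ is within $\Lambda^{-N}$ in $L^\infty$ of a $\sigma$-admissible function. Then
\[
\mathcal V_n+\eta^2\gtrsim\Lambda^{-2/\gamma}.
\]
\end{lem}

\begin{proof}
Choose $t_0\in(n,n+1)$ with $\|j(t_0)\|_{L^2}^2\le\mathcal J_n$. For large $\Lambda_1$, the function $\psi(t_0)$ satisfies \eqref{ass}. Let $v$ be the field given by Lemma \ref{lem force}. In both systems, the horizontal momentum equation has the form
\[
\partial_t(\rho u)+\dv(\rho u\otimes u-B\otimes B)-\mu\Delta u+\nabla\Pi=0 .
\]
For \eqref{cmhd}, $\Pi=P+\frac12|\mathbf b|^2-(\lambda+\mu)\dv u$. Fix $0\le\vartheta_0\in C_c^\infty(0,1)$ with integral one, put $\vartheta=\vartheta_0(\cdot-n)$, and test the equation with $\vartheta v$. The term $\nabla\Pi$ drops out. By \eqref{energy}, \eqref{density} and the embedding of $H^1$ in every $L^r$ with $r<\infty$,
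\begin{equation}\label{tested}
\iint\vartheta\,B\otimes B:\nabla v=\iint\big(\vartheta'\rho u\cdot v+\vartheta\rho u\otimes u:\nabla v-\mu\vartheta\nabla u:\nabla v\big)\lesssim\mathcal V_n^{1/2}.
\end{equation}

For $t\in(n,n+1)$, the equation for $\psi$ gives
\[
\|\psi(t)-\psi(t_0)\|_{L^2}\le\int_n^{n+1}\big(\|u\|_{L^4}\|\nabla\psi\|_{L^4}+\eta\|j\|_{L^2}\big)d\tau\lesssim(\mathcal V_n+\eta^2)^{1/2}\Lambda .
\]
Also $\|B(t)-B(t_0)\|_{L^2}^2\le\|\psi(t)-\psi(t_0)\|_{L^2}\|j(t)-j(t_0)\|_{L^2}$ and $\|B\|_{L^2}\lesssim1$. It follows that
\[
\int\vartheta\,\|(B\otimes B)(t)-(B\otimes B)(t_0)\|_{L^1}\,dt\lesssim(\mathcal V_n+\eta^2)^{1/4}\Lambda .
\]
Combining this with \eqref{tested} and $\mathcal V_n\lesssim1$, we find $\Lambda^{-N}\lesssim(\mathcal V_n+\eta^2)^{1/4}\Lambda$. This is the assertion, because $2/\gamma=4N+4$.
\end{proof}

\subsection{Estimate in the neutral layer}
We turn to the data of Theorem \ref{thm1}, and allow $\eta=0$ for smooth solutions. In this subsection $\delta$ is a free parameter, and
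\[
W(t)=\int_{\{\psi(t)<2\delta\}}|\nabla\psi|^2 .
\]
We test the vorticity equation with the stream function of a pure strain, cut off along field lines.

\begin{lem}\label{lem layer}
There is $c_0\in(0,\frac14)$ such that, if $0<\delta\le c_0$, $\eta T\le c_0$ and $\psi<\delta$ on $[0,T]\times\partial\cR$, then
\[
T\lesssim\delta^{-1}+\int_0^T\big(W^{1/2}+\delta^{-1}\|\nabla u\|_{L^2}\big)\|j\|_{L^2}\,dt .
\]
\end{lem}

\begin{proof}
By symmetry, the energy identities hold on $\cR$ as well as on $\T^2$. The function $(\psi-\delta)_+$ vanishes at $x=0$ and $x=\frac14$, and $\frac{d}{dt}\|\psi\|_{L^2}^2=-2\eta\|\nabla\psi\|_{L^2}^2$. Hence
\[
\int_\cR\psi_x^2\ge16\pi^2\int_\cR(\psi-\delta)_+^2\ge16\pi^2\int_\cR\psi_0^2-C(\delta+\eta T).
\]
Also $\int_\cR|\nabla\psi|^2\le\int_\cR(|u_0|^2+|\nabla\psi_0|^2)$. By \eqref{rayleigh}, for small $c_0$,
\begin{equation}\label{aniso}
\int_\cR(\psi_x^2-\psi_y^2)=2\int_\cR\psi_x^2-\int_\cR|\nabla\psi|^2\gtrsim1\qquad\text{on }[0,T].
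\end{equation}

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put $\Theta=\chi(\psi/\delta)\,xy$ in $\cR$. This function vanishes near $\partial\cR$, and we extend it by zero. The vorticity $\omega=\partial_xu_2-\partial_yu_1$ solves $\partial_t\omega+u\cdot\nabla\omega=\mu\Delta\omega+B\cdot\nabla j$. Therefore
\begin{equation}\label{virial}
-\int j\,B\cdot\nabla\Theta=\frac{d}{dt}\int\omega\Theta-\int\omega\big(\partial_t\Theta+u\cdot\nabla\Theta+\mu\Delta\Theta\big).
\end{equation}

With $w=(x,-y)$ we have $B\cdot\nabla\Theta=\chi(\psi/\delta)\,w\cdot\nabla\psi$. After integration by parts, the left side of \eqref{virial} becomes
\[
\int_\cR\chi(\psi/\delta)(\psi_x^2-\psi_y^2)+\frac1{2\delta}\int_\cR\chi'(\psi/\delta)|\nabla\psi|^2\,w\cdot\nabla\psi .
\]
This differs from the left side of \eqref{aniso} by at most
\[
W+\frac C\delta W^{1/2}\Big(\int_{\{\psi<2\delta\}}|\nabla\psi|^4\Big)^{1/2}\lesssim W^{1/2}\|j\|_{L^2}.
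\]
Here we used Lemma \ref{lem LV} and $\|\nabla\psi\|_{L^2}\lesssim\|j\|_{L^2}$. The same two bounds give $\|\Delta\Theta\|_{L^2}\lesssim\delta^{-1}\|j\|_{L^2}$.

Next,
\[
\partial_t\Theta+u\cdot\nabla\Theta=\chi(\psi/\delta)\,u\cdot\nabla(xy)+\frac\eta\delta\chi'(\psi/\delta)\,xy\,j .
\]
By symmetry, $u$ has mean zero. So the last integral in \eqref{virial} is bounded by
\[
C\|\nabla u\|_{L^2}^2+C\delta^{-1}\|\nabla u\|_{L^2}\|j\|_{L^2}.
\]
Finally, $|\int\omega\Theta|\le\|u\|_{L^2}\|\nabla\Theta\|_{L^2}\lesssim\delta^{-1}$. We integrate \eqref{virial} over $[0,T]$ and use \eqref{aniso} and \eqref{energy} to conclude.
\end{proof}

\section{Closure of the a priori estimates and proofs of the theorems}\label{clo}

In each proof we compare an estimate of Section \ref{apr} with the dissipation available in \eqref{energy}.

\subsection{Proof of Theorem \ref{thm1}}
Let $\tau=\eta T\in[\eta^{1/4},c_2]$, and set
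\[
\delta=c_1\tau^{4/5}|\log\tau|^{-2/5},
\]
where $c_1,c_2\le c_0$ will be chosen below. Suppose that $\Phi(T)<\delta$. We have $\max\psi(t)\le\max\psi_0=\mathcal M(0)$, so $\max_{\partial\cR}\psi(t)\le\Phi(T)<\delta$ on $[0,T]$. Thus Lemma \ref{lem layer} applies.

The equation for $\psi$ gives $\frac12\frac{d}{dt}\int(2\delta-\psi)_+^2=-\eta W$. The form of $\psi_0$ gives $|\{\psi_0<2\delta\}|\lesssim\delta^{1/2}|\log\delta|$. Consequently,
\[
\int_0^TW\,dt\lesssim\eta^{-1}\delta^{5/2}|\log\delta| .
\]
We insert this bound and \eqref{energy} in Lemma \ref{lem layer}, and obtain
\[
T\lesssim\eta^{-1}\delta^{5/4}|\log\delta|^{1/2}+\eta^{-1/2}\delta^{-1}.
\]
Dividing by $T$ and using $\eta^{1/2}\le\tau^2$, we find
\[
1\lesssim\frac{\delta^{5/4}|\log\delta|^{1/2}}{\tau}+\frac\tau\delta\lesssim c_1^{5/4}|\log c_1|^{1/2}+c_1^{-1}\tau^{1/5}|\log\tau|^{2/5}.
\]
The implied constants do not depend on $c_1$ or $c_2$. Choosing first $c_1$ and then $c_2$ small gives a contradiction. Hence $\Phi(T)\ge\delta$, and the theorem holds with $c=\min\{c_1,c_2\}$.\qed

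\subsection{Proof of Theorem \ref{thm2}}
Every level set of $\psi_0$ is null. So we can fix $\sigma>0$ such that $|\{z\in D:|\psi_0-c|\le4\sigma\}|\le\varepsilon/4$ for all $c$. By \eqref{slip}, \eqref{energy} and Chebyshev's inequality,
\begin{equation}\label{window}
\sup_c|\{z\in D:|\psi(t)-c|\le3\sigma\}|\le\frac\varepsilon4+\frac{C\eta t}{\sigma^2}\le\frac\varepsilon2\qquad\text{if }\eta t\le c_3,
\end{equation}
where $c_3\in(0,1)$ does not depend on $\eta$.

Let $M\le c_3/\eta$ be a positive integer such that neither alternative occurs on $[0,M]$. By \eqref{window} and Lemma \ref{lem adm}(ii), $\psi(t)$ is $\sigma$-admissible on this interval. Lemma \ref{lem diss} gives
\begin{equation}\label{VJ}
\mathcal V_n+\eta^2\gtrsim(1+\mathcal J_n)^{-1/\gamma},\qquad0\le n<M.
\end{equation}
We average over $n$ and apply Jensen's inequality and \eqref{energy}. Since $\eta^2\le1/M$, we obtain
\[
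\frac1M\gtrsim\Big(1+\frac1M\sum_{n<M}\mathcal J_n\Big)^{-1/\gamma}\gtrsim(\eta M)^{1/\gamma}.
\]
Thus $M\le C_1\eta^{-1/(1+\gamma)}$. For small $\eta$, the least integer exceeding $C_1\eta^{-1/(1+\gamma)}$ is at most $c_3/\eta$. One of the alternatives must therefore occur by that time.

To prove \eqref{peak}, let $M=\lfloor\eta^{-1/2}\rfloor$ and let $J$ be the supremum in \eqref{peak}, which we may assume finite. Put $\Lambda=\Lambda_1(1+\pi J^2)^{1/2}$. We now fix $\sigma$ by Lemma \ref{lem adm}(i), so that all the functions $\psi_0\circ X_t^{-1}$ are $\sigma$-admissible.

If $\eta^{1/2}J>\Lambda^{-N}$, then $\Lambda^{N+1}\ge\eta^{-1/2}$. Otherwise, \eqref{slip} shows that Lemma \ref{lem diss} applies for all $n<M$. Averaging over $n$ then gives
\[
\Lambda^{-2/\gamma}\lesssim M^{-1}+\eta^2\lesssim\eta^{1/2}.
\]
In both cases $\Lambda\gtrsim\eta^{-\gamma/4}$, which proves \eqref{peak} for small $\eta$.\qed

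\subsection{Proof of Theorem \ref{thm3}}
By Lemma \ref{lem adm}(i), $\psi_*$ is $\sigma_*$-admissible for some $\sigma_*<c_*/3$. If $\psi(0)=\kappa\psi_*$ with $\kappa>0$, then $\psi(0)$ is $\sigma$-admissible with $\sigma=\kappa\sigma_*$ and the same sets $U,U_1,U_2$.

Since $\psi(t)=\psi(0)\circ X_t^{-1}$, the topological conditions in the definition persist. For \eqref{mhd}, so does \eqref{adm}. For \eqref{cmhd}, conservation of mass gives, for every measurable set $Y$,
\[
\big||X_t(Y)|-|Y|\big|\le\|\rho(t)-1\|_{L^1}+\|\rho(0)-1\|_{L^1}.
\]
By \eqref{density}, the strict inequality \eqref{adm} persists if $E_*$ is small in terms of $\psi_*$ and $P$. Thus $\psi(t)$ is $\sigma$-admissible for all $t$.

Lemma \ref{lem diss} now gives \eqref{VJ} for every $n$, with $\eta=0$. By \eqref{energy},
\[
\sum_{n\ge0}(1+\mathcal J_n)^{-1/\gamma}\lesssim1 .
\]
Hence $\mathcal J_n\to\infty$. Jensen's inequality gives $1+M^{-1}\sum_{n<M}\mathcal J_n\gtrsim M^\gamma$, and \eqref{growth} follows.

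Finally, take the data of Theorem \ref{thm1} with $\eta=0$. Then $\psi=0$ on $\partial\cR$ for all time, and
\[
W=\int(2\delta-\psi)_+\,j\lesssim\delta\|j\|_{L^2}.
\]
Let $T\ge1$ and $L^2=1+T^{-1}\int_0^T\|j\|_{L^2}^2\,dt$. Lemma \ref{lem layer} yields
\[
T\lesssim\delta^{1/2}L^{3/2}T+\delta^{-1}LT^{1/2}.
\]
Taking $\delta=cL^{-3}$ with $c$ small absorbs the first term on the right. We obtain $L^2\gtrsim T^{1/4}$, which is the last assertion.\qed

\begin{thebibliography}{99}

\bibitem{BFV} R. Beekie, S. Friedlander and V. Vicol, On Moffatt's magnetic relaxation equations, \emph{Comm. Math. Phys.} 390 (2022), 1311--1339.

\bibitem{Br} F. Brock, Continuous rearrangement and symmetry of solutions of elliptic problems, \emph{Proc. Indian Acad. Sci. Math. Sci.} 110 (2000), 157--204.

\bibitem{CCL} P. Caro, G. Ciampa and R. Luc\`a, Magnetic reconnection in magnetohydrodynamics, arXiv:2209.09600.

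\bibitem{CC} D. Chae and P. Constantin, Remarks on a Liouville-type theorem for Beltrami flows, \emph{Int. Math. Res. Not.} (2015), 10012--10016.

\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain, \emph{Sci. China Math.} 65 (2022), 309--318.

\bibitem{CL} G. Ciampa and R. Luc\`a, Accelerated and fast magnetic reconnection through enhanced resistive dissipation for MHD equations, arXiv:2510.06801.

\bibitem{CH} P. Constantin and Z. Hu, Electric inertia and ideal magnetic reconnection in 2D, arXiv:2604.15568.

\bibitem{DL} G. Duvaut and J.-L. Lions, In\'equations en thermo\'elasticit\'e et magn\'etohydrodynamique, \emph{Arch. Ration. Mech. Anal.} 46 (1972), 241--279.

\bibitem{EP} A. Enciso and D. Peralta-Salas, Obstructions to topological relaxation for generic magnetic fields, arXiv:2308.15383.

\bibitem{FWZ} B. Fan, Y. Wang and W. Zhan, Radial symmetry of stationary and uniformly-rotating solutions to the 2D Euler equation in a disc, arXiv:2412.05973.

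\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi and Y. Yao, Symmetry in stationary and uniformly rotating solutions of active scalar equations, \emph{Duke Math. J.} 170 (2021), 2957--3038.

\bibitem{KY} A. Kiselev and Y. Yao, Small scale formations in the incompressible porous media equation, \emph{Arch. Ration. Mech. Anal.} 247 (2023), Paper No. 1.

\bibitem{LLWX} L.-A. Li, Q. Li, J. Wu and X. Xu, Global stability of 3D compressible non-resistive MHD: hidden damping and rational background fields, arXiv:2609.14244.

\bibitem{LV} P.-L. Lions and C. Villani, R\'egularit\'e optimale de racines carr\'ees, \emph{C. R. Acad. Sci. Paris S\'er. I Math.} 321 (1995), 1537--1541.

\bibitem{LS} D. W. Longcope and H. R. Strauss, The coalescence instability and the development of current sheets in two-dimensional magnetohydrodynamics, \emph{Phys. Fluids B} 5 (1993), 2858--2869.

\bibitem{LSC} N. F. Loureiro, A. A. Schekochihin and S. C. Cowley, Instability of current sheets and formation of plasmoid chains, \emph{Phys. Plasmas} 14 (2007), 100703.

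\bibitem{Mo} H. K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 1, \emph{J. Fluid Mech.} 159 (1985), 359--378.

\bibitem{PZZ} R. Pan, Y. Zhou and Y. Zhu, Global classical solutions of three dimensional viscous MHD system without magnetic diffusion on periodic boxes, \emph{Arch. Ration. Mech. Anal.} 227 (2018), 637--662.

\bibitem{PMW} W. Park, D. A. Monticello and R. B. White, Reconnection rates of magnetic fields including the effects of viscosity, \emph{Phys. Fluids} 27 (1984), 137--149.

\bibitem{Pa57} E. N. Parker, Sweet's mechanism for merging magnetic fields in conducting fluids, \emph{J. Geophys. Res.} 62 (1957), 509--520.

\bibitem{Pa72} E. N. Parker, Topological dissipation and the small-scale fields in turbulent gases, \emph{Astrophys. J.} 174 (1972), 499--510.

\bibitem{ST} M. Sermange and R. Temam, Some mathematical questions related to the MHD equations, \emph{Comm. Pure Appl. Math.} 36 (1983), 635--664.

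\bibitem{Sw} P. A. Sweet, The neutral point theory of solar flares, in \emph{Electromagnetic Phenomena in Cosmical Physics}, Cambridge Univ. Press, 1958, 123--134.

\bibitem{Sy} S. I. Syrovatskii, Formation of current sheets in a plasma with a frozen-in strong magnetic field, \emph{Sov. Phys. JETP} 33 (1971), 933--940.

\bibitem{WaZh} Y. Wang and W. Zhan, A Liouville theorem for the Euler equations in a disk, arXiv:2306.00302.

\bibitem{WZ} J. Wu and X. Zhai, Global small solutions to the 3D compressible viscous non-resistive MHD system, \emph{Math. Models Methods Appl. Sci.} 33 (2023), 2629--2656.

\end{thebibliography}

\end{document}
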